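\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{fact}[tm]{Fact}
\newtheorem{rmk}[tm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Br}{\mathfrak B}
\newcommand{\tL}{\widetilde L}
\newcommand{\bG}{\overline G}

\title[Hodge numbers and the fundamental group]{The Hodge numbers of a rigid local system are not determined by the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two smooth projective surfaces with the same fundamental group, a finite central extension of an arithmetic lattice in $SU(p,q)$, on which the same rigid local system has different Hodge numbers. One surface maps generically finitely to a Shimura variety; the other has no nonconstant holomorphic map to any Shimura variety.
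\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected complex projective variety. Non-Abelian Hodge theory matches the semisimple representations of $\pi_1(X)$ with certain Higgs bundles on $X$. The Higgs side has two structures that are defined using the complex structure of $X$: the Hitchin morphism, and the action of $\Gm$ which scales the Higgs field. One would like to know how much of them the group $\pi_1(X)$ remembers. We show that it does not remember even the discrete invariants of the $\Gm$-action (Theorem \ref{main}).

\subsection{Hodge numbers of rigid local systems}$\;$

De Cataldo and Maulik \cite{dCM} proved that the perverse filtration of the Hitchin morphism is locally constant in smooth projective families. They regard this as evidence for a $P=W$ identity in all dimensions, which would make that filtration an invariant of the fundamental group. For curves, $P=W$ was conjectured in \cite{dCHM} and proved for $GL_r$ in \cite{MS,HMMS}; see \cite{Su} for reductive groups.

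The same question can be asked of the $\Gm$-action, which is the non-Abelian Hodge decomposition \cite{Si1}. Its fixed points are the polarizable complex variations of Hodge structure. A rigid irreducible local system is always fixed, so it has Hodge numbers, well defined up to a shift of the indices. These numbers are locally constant too: by \cite{Si2}, in a family of varieties they are the multiplicities of the weights of a continuous family of stable fixed points. In the Abelian case the Hodge numbers $h^{1,0}=h^{0,1}=b_1/2$ depend only on $\pi_1(X)$. In the non-Abelian case, conjugating the complex structure reverses their order. One might expect that, when the algebraic monodromy group is simple, nothing else can happen.

\begin{tm}\label{main} {\rm ({\bf One group with two Hodge structures})}
For every $k\geq 20000$ there are a torsion-free arithmetic lattice $\Gamma\subset SU(10k+1,2k)$, a central extension $\Pi$ of $\Gamma$ by a finite group, and smooth projective surfaces $X$, $X'$ with
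\[
\pi_1(X)\cong\Pi\cong\pi_1(X'),
\]
with the following property. The local system $\V$ defined by the standard representation is irreducible and cohomologically rigid, and its Hodge numbers are
\[
(k,\;10k+1,\;k)\ \text{ on } X,\qquad\qquad (2k,\;10k+1)\ \text{ on } X'.
\]
\end{tm}

Let $\mathcal D$ be the bounded symmetric domain of $SU(10k+1,2k)$.

\begin{cor}\label{siu} {\rm ({\bf Maps to Shimura varieties})}
The homomorphism $\Pi\to\Gamma$ is induced by a generically finite holomorphic map $X'\to\Gamma\backslash\mathcal D$. On the other hand, every equivariant holomorphic map from the universal cover of $X$ to a bounded symmetric domain is constant. In particular, the classifying map $X\to\Gamma\backslash\mathcal D$ is not homotopic to a holomorphic or antiholomorphic map.
\end{cor}

Thus $\V$ comes from a family of Abelian varieties on $X'$, whereas every polarized family of Abelian varieties on $X$ is isotrivial.

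Both statements are deduced in \S\ref{surfaces} from Theorem \ref{kernel}, which determines, up to a finite group, the kernel of the monodromy of a family of elliptic surfaces.

\begin{rmk}{\rm
We do not claim that $X$ and $X'$ are homotopy equivalent, and we do not compute the finite kernel of $\Pi\to\Gamma$. The bound on $k$ is only for convenience. Our results do not bear on the validity of $P=W$ itself.}
\end{rmk}

\subsection{Motivation from strong rigidity}$\;$

Siu \cite{Siu} proved that a harmonic map of large enough rank, from a compact K\"ahler manifold to a quotient of an irreducible classical bounded symmetric domain of dimension at least two, is holomorphic or antiholomorphic. Carlson and Toledo \cite{CT1} studied maps of smaller rank, and Simpson \cite{Si1} showed that the real Zariski closure of a rigid representation is of Hodge type. These results restrict the possible Hodge structures on a K\"ahler group. Corollary \ref{siu} shows that Siu's hypothesis on the rank cannot be replaced by asking that the map be surjective on fundamental groups with finite kernel. We know of no earlier example of the phenomenon in Theorem \ref{main}.

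We use several ideas of others. Producing projective groups by linear sections that miss a small boundary goes back to Toledo \cite{To}, and finite central extensions of lattices appear as projective groups in \cite{CK}. Kernels of monodromy representations on eigenspaces of cohomology were studied by Carlson and Toledo \cite{CT2}. Proposition \ref{k3} rests on Looijenga's period map for triangle singularities \cite{Lo}. The relations in the proof of Lemma \ref{par} are modelled on those of van der Lek \cite{vdL}. The algebraic input is Voronetsky's theorem \cite{Vo} on the Steinberg groups introduced by Petrov \cite{Pe}.

\subsection{Outline}$\;$

\S\ref{notation} collects the results that we quote, and derives a criterion for a kernel to be central.

\S\ref{mono} studies elliptic surfaces with an automorphism of order three, and a quotient $G$ of the fundamental group of their parameter space. The group $G$ is generated by reflections attached to arcs between marked points of $\C^*$ (\S\ref{arcs}). We determine the relations among them in three stages: in a disk with eight points, using K3 surfaces (\S\ref{eight}); in a large disk (\S\ref{large}); and in all of $\C^*$ (\S\ref{annulus}). A degree computation then shows that the monodromy representation of $G$ has finite kernel (\S\ref{finite}).

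\S\ref{surfaces} constructs $X$ and $X'$.

\section{Notation}\label{notation}

\subsection{General notation}$\;$

We put $\omega=e^{2\pi i/3}$. A \emph{variation} is a polarizable complex variation of Hodge structure. The second homology of a surface is given the \emph{negative} of its intersection form, written $(\ ,\ )$. A \emph{root} is a vector of norm $2$. A \emph{hyperbolic pair} is a pair of isotropic vectors with product $1$; over $\Z$ it spans the lattice $\mathsf U$.

\begin{fact}\label{vhs} {\rm ({\bf Variations} \cite[1.12--1.13]{De}, \cite[\S9]{Gr})}
On a smooth projective variety, every variation is a direct sum of variations with irreducible monodromy, and an irreducible local system underlies at most one variation up to shift. A variation with discrete monodromy on a dense Zariski open subset of a smooth variety extends whenever its local system does.
\end{fact}

\begin{fact}\label{lef} {\rm ({\bf Lefschetz theorem} \cite[II.5.1]{GM})}
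A general linear section of dimension at least two of a smooth connected quasi-projective variety has the same fundamental group as that variety.
\end{fact}

\begin{fact}\label{lat} {\rm ({\bf Arithmetic groups})}
Let $L$ be a nondegenerate Hermitian $\Z[\omega]$-lattice containing $100$ mutually orthogonal hyperbolic pairs, and let $\Gamma\subset SU(L)$ be a subgroup.
\begin{enumerate}
\item If $\Gamma$ contains lattices in the unipotent radicals of two opposite proper parabolic subgroups, it has finite index in $SU(L)$ \cite{BM}.
\item If $\Gamma$ has finite index, it is finitely presented and $H^2(\Gamma,\Q)\cong\Q$ \cite{Bo}. Moreover $H^1(\Gamma,-)$ vanishes on finite-dimensional complex representations, and every Zariski dense homomorphism from $\Gamma$ to a noncompact adjoint simple real group extends to the ambient Lie group \cite{Ma}.
\end{enumerate}
\end{fact}

\begin{fact}\label{sing} {\rm ({\bf Milnor lattices} \cite[Ch.~2]{AGV}, \cite{Eb})}
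Let $b(\xi)$ be holomorphic on a closed disk, with $m$ simple zeros, all interior. The surface $y^2=x^3+b(\xi)$ is a Milnor fiber of $y^2=x^3+\xi^m$. Its second homology is an even lattice, nondegenerate if $6\nmid m$ and unimodular if $m$ is prime to $6$. Let $\eta$ be induced by $x\mapsto\omega x$.
\begin{enumerate}
\item An arc $\gamma$ joining two zeros defines a sublattice $R(\gamma)$ of type $A_2$. It is a free $\Z[\eta]$-module of rank one, generated by any of its roots. The homology is the direct sum of the $R(\gamma)$ over any embedded spanning tree.
\item For a chain of arcs $\gamma_1,\dots,\gamma_{m-1}$ there are bases of roots $\alpha_{2j-1},\alpha_{2j}$ of the $R(\gamma_j)$ with
\begin{equation}\label{gram}
(\alpha_i,\alpha_j)=1\ \text{ if } |i-j|\in\{1,2\},\qquad(\alpha_i,\alpha_j)=0\ \text{ if }|i-j|\geq3.
\end{equation}
\item The half twist $\sigma_\gamma$ acts as a product of two distinct reflections of $R(\gamma)$. If $\gamma'$ meets $\gamma$ only in one endpoint and $v$ is a root of $R(\gamma')$, then $\sigma_\gamma v-v$ is a root of $R(\gamma)$.
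\item For $m=7$ the lattice is $E_8\oplus\mathsf U^2$, and the reflections in the $\alpha_j$ generate all isometries of real spinor norm one \cite[Thm.~34]{Eb}.
\end{enumerate}
\end{fact}

Formula \eqref{gram} is Gabrielov's matrix for $A_2\otimes A_{m-1}$, after reordering the basis and changing signs.

\subsection{Eichler transformations and Steinberg groups}$\;$

Let $L$ be an even lattice, $a\in L$ isotropic and $w\in a^\perp$. The \emph{Eichler transformation}
\[
E(a,w):\ v\longmapsto v+(v,a)w-(v,w)a-\tfrac12(w,w)(v,a)a
\]
is additive in $w$, and $gE(a,w)g^{-1}=E(ga,gw)$ for every isometry $g$. We have $E(a,a)=1$, and $E(a,b)=E(b,a)^{-1}$ if $b$ is also isotropic. In $E_8\oplus\mathsf U^2$, these transformations lie in the group of Fact \ref{sing}(4). By Eichler's criterion, they generate a group which is transitive on primitive vectors of any given norm \cite[Prop.~3.3]{GHS}.

Now let $\mathcal O$ be $\Z$ or $\Z[\omega]$. Let $L$ be a nondegenerate Hermitian $\mathcal O$-lattice, even if $\mathcal O=\Z$, with an orthogonal decomposition
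\[
L=L_0\oplus\bigoplus_{i=1}^r(\mathcal Oe_i+\mathcal Of_i),\qquad r\geq4,
\]
where the $e_i,f_i$ are hyperbolic pairs. We let $a,b,c$ range over the $e_i$ and $f_i$, and write $a^*$ for the partner of $a$. Let $U_a$ be the group of isometries
\[
v\longmapsto v+\langle v,a\rangle w-\langle v,w\rangle a-\kappa\langle v,a\rangle a,\qquad w\perp a,a^*,\quad \kappa\in\mathcal O,\quad\kappa+\bar\kappa=\langle w,w\rangle.
\]
It is generated by its subgroups $U_a^0=\{w\in L_0\}$ and $U_{ab}=U_{ba}=\{w\in\mathcal Ob,\ \kappa=0\}$, for $b\neq a,a^*$. These have \emph{weights} $\epsilon_a$ and $\epsilon_a+\epsilon_b$, where $\epsilon_{a^*}=-\epsilon_a$. The commutator of two such subgroups, whose weights are not negatively proportional, is expressed by Chevalley's formula in terms of the subgroups whose weights are positive combinations of the two. The \emph{Steinberg group} is the free product of these subgroups modulo these commutator relations.

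\begin{fact}\label{vor} {\rm ({\bf Centrality of $K_2$} \cite{Vo})}
The kernel of the action of the Steinberg group on $L$ is central.
\end{fact}

This is the main theorem of \cite{Vo}, for the odd form algebra of $L$ with the maximal form parameter. That algebra is finite over $\Z$ and has an orthogonal hyperbolic family of rank $r\geq4$.

\begin{lm}\label{crit}
Let a group $F$ act on $L$ by isometries, and be generated by subgroups $N_a$ which map isomorphically onto the $U_a$. Let $N_a^0,N_{ab}\subset N_a$ correspond to $U_a^0,U_{ab}$. Assume that $N_{ab}=N_{ba}$, and that $N_b^0$ and $N_{bc}$ normalize $N_a$ whenever $b,c\notin\{a,a^*\}$. Then the kernel of the action is central in $F$.
\end{lm}

\begin{proof}
Take two weights that are not negatively proportional. There is an $a$ such that $\epsilon_a$ occurs in one of them and $\epsilon_{a^*}$ in neither. One of the two subgroups then lies in $N_a$ and the other normalizes $N_a$. So both sides of the commutator relation lie in $N_a$, and the relation holds because it holds in $U_a$. Thus $F$ is a quotient of the Steinberg group.
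\end{proof}

\section{Elliptic surfaces and their monodromy}\label{mono}

The goal of this section is Theorem \ref{kernel}.

\subsection{The family}\label{family}$\;$

Fix $k\geq20000$ and put $n=6k+1$. Let $V$ be the affine space of polynomials
\[
f=x^3+uA(u^3)\,x+B(u^3),\qquad\deg A\leq4k,\quad B\text{ monic of degree }n.
\]
The surface $S_f=\{y^2=f\}$ has the automorphism $\iota(x,y,u)=(\omega x,y,\omega^{-1}u)$. Giving $x,y,u$ the weights $2n,3n,2$ defines an action of $\Gm$ on the family, with positive weights on $V$.

A smooth $S_f$ is the complement of the zero section and of a fiber of type $I_0^*$ in an elliptic surface with $\chi(\mathcal O)=3k+1$. The holomorphic $2$-forms of that surface have the basis
\[
\theta_j=u^j\,du\wedge dx/y,\qquad0\leq j<3k,
\]
and $H_2(S_f,\Q)$ is the orthogonal complement of the removed curves. Let $H\subset H_2(S_f,\C)$ be the $\omega$-eigenspace of $\iota$, with its Hermitian form $\langle\ ,\ \rangle$.

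By Thom--Sebastiani, $H_2(S_f,\C)$ is the tensor product of the reduced permutation representations of $\iota$ on the roots of $x^3-1$ and of $u^{3n}-1$. Hence $\dim H=2n-1$. Since $\iota^*\theta_j=\omega^{-j}\theta_j$, the spaces $H$ form a variation with Hodge numbers $(k,10k+1,k)$ and signature $(10k+1,2k)$.

Let $\Delta\subset V$ be the closure of the set of $f$ for which $S_f$ has a singular point with $u\neq0$. Being singular at a given such point imposes three independent linear conditions, so $\Delta$ is an irreducible hypersurface. Its general member has one $\iota$-orbit of three nodes, so a meridian of $\Delta$ acts on $H$ as a reflection of order two. The rest of the discriminant is the hyperplane $B(0)=0$. Its general member has one node, fixed by $\iota$, with invariant vanishing cycle. Thus $H$ is a representation of $\pi_1(V\setminus\Delta)$.

We need three more loops. Let $z_\infty$ be the orbit of a point of $V\setminus\Delta$ under $S^1\subset\Gm$. Next, fix $u_0\neq0$, put $\xi=u-u_0$, and write $f=x^3+a(\xi)x+b(\xi)$. Choose two points of $V$, and weights, as follows:
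\[
\begin{array}{lll}
f_{13}: & \operatorname{ord}a=5,\ \operatorname{ord}b\geq8, & \operatorname{wt}(x,y,\xi)=(10,15,4),\\
f_{14}: & \operatorname{ord}a\geq6,\ \operatorname{ord}b=8, & \operatorname{wt}(x,y,\xi)=(8,12,3).
\end{array}
\]
They have an orbit of singular points of type $E_{13}$, respectively $E_{14}$, and we require that they have no others.

In each case, the coefficients of the monomials $\xi^jx$ and $\xi^j$ of weight less than $d=\operatorname{wt}(y^2)$ are part of a system of affine coordinates centered at $f_i$. Give such a coefficient the weight $d-\operatorname{wt}(\text{monomial})$, and give the other coordinates weight one. Let $z_i$ be the loop $t\mapsto f_i+t\cdot p$, where $p$ is general, $t$ acts with these weights, and $|t|$ is a small constant. The choices form a connected family, so the conjugacy class of $z_i$ is well defined.

Let $Y$ be the weighted projective compactification of $V$, blown up at $f_{13}$ and $f_{14}$ with these weights. It is a normal projective variety, and $z_\infty,z_{13},z_{14}$ go around its three new divisors.

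\begin{lm}\label{bdry}
The loops $z_\infty,z_{13},z_{14}$ act trivially on $H$. The local monodromy groups of $H$ are finite at all points of $Y$ outside a closed subset of codimension at least three.
\end{lm}

\begin{proof}
A surface $y^2=x^3+ax+b$ has only rational double points, unless $a$ and $b$ vanish to orders at least $4$ and $6$ at the same point. In $V$ this happens in codimension nine if the point is $u\neq0$. At $u=0$ it means $A(0)=B(0)=B'(0)=0$, which has codimension three. Elsewhere the local monodromy lies in a product of finite Weyl groups. Since the $\Gm$-action lifts to the family, $z_\infty$ acts trivially, and the same conclusion holds along the divisor at infinity.

The local monodromy at $f_i$ is trivial on the orthogonal complement of the vanishing cycles, and the Milnor lattices of $E_{13}$ and $E_{14}$ are nondegenerate. So it suffices to consider the action on those lattices. Rescale $x,y,\xi$ by the powers of $t$ given by their weights. The family $f_i+t\cdot p$ then extends over $t=0$, with limit the corresponding deformation of the quasi-homogeneous singularity. The monodromy near $(0,p)$ is trivial if this limit is smooth, and finite if it has rational double points. The remaining $p$ have codimension at least three, as before.
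\end{proof}

Let $G$ be the quotient of $\pi_1(V\setminus\Delta)$ by the normal subgroup generated by $z_\infty$, $z_{13}$, $z_{14}$ and the square of a meridian of $\Delta$. It acts on $H$ with determinant $\pm1$. For a subgroup $F\subset G$, we write $F^+$ for its subgroup of determinant one.

\begin{tm}\label{kernel} {\rm ({\bf The kernel of the monodromy})}
The kernel $K$ of the action of $G$ on $H$ is finite and central in $G^+$. The image $\Gamma_0$ of $G^+$ has finite index in $SU(L)$, for a Hermitian $\Z[\omega]$-lattice $L\subset H$.
\end{tm}

\subsection{Arcs and disks}\label{arcs}$\;$

The part of $V\setminus\Delta$ where $A=0$ is the configuration space of $n$ points of $\C^*$, the roots of $B$. (The proof of Lemma \ref{gen} shows that the points with $A=B(0)=0$ lie in $\Delta$.) We take as base point a configuration on the unit circle, and call its points \emph{marked}. Let $\Br$ be the fundamental group of this configuration space; it maps to $G$.

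Let $\widetilde S$ be the pull-back of the base surface $S$ by $u=e^\zeta$. The $\zeta$-plane is the universal cover of the punctured $u^3$-plane $\C^*$. Put $\tL=H_2(\widetilde S,\Z)$. It carries commuting actions of $\Br$, of $\eta$, and of the lift $q:(x,y,\zeta)\mapsto(\omega x,y,\zeta-2\pi i/3)$ of $\iota$. The projection to $H$, multiplied by $\sqrt3$, is a map $\pi:\tL\to H$ with
\[
\pi(qv)=\omega\,\pi(v),\qquad\langle\pi v,\pi w\rangle=\sum_{m\in\Z}(v,q^mw)\,\omega^m.
\]
Put $L=\pi(\tL)$. It spans $H$ by Fact \ref{sing}(1).

Let $\gamma\subset\C^*$ be an arc joining two marked points. Contracting it gives an orbit of $A_2$-singularities, for which $V$ is versal. The local fundamental group is the braid group on three strands. Its image $W_\gamma\subset G$ is the symmetric group $S_3$, and it contains $\sigma_\gamma$. Its involutions $r_v$ are meridians. They are indexed by the roots $\pm v$ of a lift of $\gamma$, and $r_v$ acts on $H$ as the reflection in $\pi v$.

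Conjugation by $\Br$ permutes the $W_\gamma$ as $\Br$ permutes the arcs. Disjoint arcs can be contracted at the same time, and the resulting singularities deform independently, so their groups commute.

We call the $n$ arcs of the unit circle between consecutive marked points the \emph{standard arcs}. For a marked point $p$, let $\tau_p\in\Br$ move $p$ along its radius towards $0$, once around $0$, and back.

\begin{lm}\label{gen}
The element $\tau_p$ is a meridian of $\Delta$, so $\tau_p^2=1$ in $G$. The groups $W_\gamma$ of the standard arcs generate $G$.
\end{lm}

\begin{proof}
Suppose that $A=0$ and that $B$ has simple roots, one of them $0$. Then $f$ has a singular point of type $x^3+u^3$, with Milnor number four. For a nearby $f$ with $A(0)\neq0$, it splits into a Morse point at the origin and one free orbit of critical points. So each nearby line in the direction of the constant term meets $\Delta$ locally in one point. Hence $\Delta$ is smooth there and transverse to that direction. This proves the first assertion.

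The hypersurface $\Delta$ is $\Gm$-stable and does not contain the axis of the constant term. Its equation is therefore monic in the constant term, and a general line in that direction carries generators of $\pi_1(V\setminus\Delta)$. Choose this line close to a general line of the same direction inside $\{A=0\}$. We see that $G$ is generated by $\Br$ and by the local groups at the points where the second line meets $\Delta$. These local groups are of the form $W_\gamma$, or are generated by an element of $\Br$.

The group $\Br$ is generated by the standard half twists and a rotation, so it normalizes the subgroup generated by the standard $W_\gamma$. That subgroup thus contains every $W_\gamma$ and is normal in $G$. It contains a meridian of the irreducible hypersurface $\Delta$, so it is $G$.
\end{proof}

By a \emph{disk} we mean a closed disk $D\subset\C^*$ whose boundary contains no marked point; $|D|$ is the number of marked points in it. A lift of $D$ defines a lattice $L_D\subset\tL$, on which $\pi$ preserves the form. Let $G_D$ be generated by the $W_\gamma$ with $\gamma\subset D$. The arcs of a chain through the marked points of $D$ suffice, because their half twists generate the braid group of $D$. When $L_D$ is nondegenerate, the actions of $G_D$ on $L_D$ and on $H$ have the same kernel.

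\subsection{Disks with eight points}\label{eight}$\;$

\begin{pr}\label{k3}
If $|D|\leq8$, then $G_D$ acts faithfully on $H$.
\end{pr}

\begin{proof}
We may assume that $|D|=8$. All such disks are equivalent under $\Br$, so we may take $f_{14}$ with $A=0$, and $D$ a small disk around the eightfold root of $B$.

Let $\mathcal U$ be the space of smooth surfaces $y^2=x^3+a(\xi)x+b(\xi)$ with $\deg a\leq5$ and $b=\xi^8+b_6\xi^6+\dots+b_0$. The rescaling in the proof of Lemma \ref{bdry} carries any compact subset of $\mathcal U$ into $V\setminus\Delta$. We get a homomorphism $\pi_1(\mathcal U)\to G$ whose image contains $G_D$, and acts on $H$ through its monodromy on $L_D$. It takes meridians to meridians. The loops $z_{14}$ and $z_{13}$ make sense in $\mathcal U$, with centers $(a,b)=(0,\xi^8)$ and $(\xi^5,\xi^8)$. It suffices to prove that these two loops and the squares of the meridians normally generate the kernel of $\pi_1(\mathcal U)\to O(L_D)$.

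Consider all smooth surfaces with $\deg a\leq5$ and $\deg b\leq8$, together with a square root $\beta$ of the coefficient $b_8$, such that $(a_5,\beta)\neq(0,0)$. Take them modulo the substitutions $(x,y,\xi)\mapsto(\lambda^2x,\lambda^3y,\lambda\xi+c)$, which are those preserving $d\xi\wedge dx/y$. Both $a_5$ and $\beta$ have weight one. So the quotient $\mathcal K$ is a manifold, and $\mathcal U=\{\beta\neq0\}\subset\mathcal K$.

Each surface compactifies to an elliptic K3 surface with a section. The fiber at infinity has type $IV^*$ if $\beta\neq0$, in which case $\beta$ labels its branches, and type $III^*$ if $\beta=0$. Thus $\mathcal K$ parametrizes, without repetition, K3 surfaces with a $2$-form and a marked sublattice $\mathsf U\oplus E_6$ of the Picard lattice. The orthogonal complement of this sublattice is $L_D$.

Let $\Omega\subset L_D\otimes\C$ be the punctured cone over the period domain; it is a $\C^*$-bundle over a contractible space. By the Torelli theorem \cite{Hu}, the monodromy cover of $\mathcal K$ is an open subset of $\Omega$; compare \cite{Lo}. By surjectivity of the period map, every point of $\Omega$ comes from an elliptic K3 surface with a section, in which $E_6$ lies in a fiber of type $IV^*$, $III^*$ or $II^*$. The last case has codimension two. So, in codimension one, the complement of our open set consists of the hyperplanes along which the affine surface acquires a node.

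It follows that the kernel of $\pi_1(\mathcal K)\to O(L_D)$ is normally generated by the squares of the meridians and by a loop that turns the $2$-form once. The form has weight $8+3-12=-1$, so $z_{14}$ is such a loop.

Finally, the kernel of $\pi_1(\mathcal U)\to\pi_1(\mathcal K)$ is normally generated by a meridian of $\{\beta=0\}$. Rescaling $x,y,\xi$ by $t^{10},t^{15},t^4$ turns the loop $z_{13}$ into the loop $\beta=t$, with the other coefficients fixed, and multiplies the form by $t^{\pm1}$. So that meridian is $z_{13}z_{14}^{\pm1}$.
\end{proof}

\subsection{Large disks}\label{large}$\;$

Let $D$ be a disk with $|D|\geq19$ and $|D|\equiv1\pmod6$. Choose a chain of arcs in $D$ and a basis $\alpha_1,\dots,\alpha_\mu$ of $L_D$ as in \eqref{gram}, and put $s_j=r_{\alpha_j}$. By Proposition \ref{k3}, three consecutive $s_j$ satisfy all the relations of the corresponding reflections. Also $s_i$ and $s_j$ commute if $|i-j|\geq3$.

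Put $\Lambda=\langle\alpha_1,\dots,\alpha_{12}\rangle\cong E_8\oplus\mathsf U^2$ and $W=\langle s_1,\dots,s_{12}\rangle$. The group $W$ acts faithfully on $\Lambda$ and contains its Eichler transformations. By \eqref{gram}, the vector
\[
e=-\alpha_1+\alpha_2+\alpha_3-2\alpha_4+2\alpha_6-\alpha_7-\alpha_8+\alpha_9
\]
satisfies $(e,\alpha_j)=\delta_{j,11}$. So $e$ is primitive and isotropic, and $e^\perp$ is spanned by the $\alpha_j$ with $j\neq11$. Let $P$ be generated by the stabilizer $W_e$ and the $s_j$ with $j\geq13$.

\begin{lm}\label{par} {\rm ({\bf Lifting Eichler transformations})}
There is a homomorphism $T:e^\perp\to G_D$, equivariant for $P$, such that $T(e)=1$ and $T(v)$ acts as $E(e,v)$.
\end{lm}

\begin{proof}
Let $M_j=e^\perp\cap\langle\alpha_1,\dots,\alpha_j\rangle$ and $P_j=\langle W_e,s_{13},\dots,s_j\rangle$. We construct a $P_j$-equivariant $T:M_j\to\langle s_1,\dots,s_j\rangle$ by induction on $j\geq12$. For $j=12$ the lifts exist in $W$. For $j=13,14$ they are obtained from those by conjugation with $s_{13}$ and $s_{14}$. In these cases additivity and equivariance follow from Proposition \ref{k3}.

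Let $j\geq14$, and put $v=\alpha_{j+1}$ and $d=\alpha_{j-1}-\alpha_j$. The group $P'=\langle P_{j-2},r_d\rangle$ fixes $v$ and commutes with $r_v$. Moreover $P_j=\langle P',s_j\rangle$, and $M_j\cap v^\perp=M_{j-2}+\Z d$.

\emph{We claim that $r_v$ commutes with $T(M_j\cap v^\perp)$.} This is clear for $T(M_{j-2})$. If $j\geq15$, then $\alpha_{j-3}\in M_{j-2}$ and $(d,\alpha_{j-3})=1$. So $T(d)$ is the commutator of $T(\alpha_{j-3})$ with $r_d$, and the claim follows.

If $j=14$, then $d-e$ is orthogonal to $\Lambda$. By Eichler's criterion there are $g\in W$ and $w\in\Lambda$ with $(ge,e)=(w,e)=0$ and $(w,ge)=1$. The root $gd=d-e+ge$ is orthogonal to $e$, and $(w,gd)=1$. By Proposition \ref{k3},
\[
T(d)=[\,T(w),\,gr_dg^{-1}\,]\cdot T(ge)^{-1}.
\]
This lies in $\langle W,r_d\rangle$, which commutes with $r_v$. The claim is proved.

Put $w=-\alpha_j$, $p=\alpha_{j-2}$ and $g=r_pr_wr_v$. By the braid relations and the claim, conjugation by $g$ takes $r_p,r_w,T(p)$ to $r_w,r_v,T(w)$. Define $T(v)=gT(w)g^{-1}$. Conjugating the known relations among $r_p,r_w,T(p),T(w)$ gives
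\begin{gather*}
[T(w),T(v)]=1,\qquad r_vT(v)r_v=T(v)^{-1},\\
r_vT(w)r_v=T(w)T(v)=r_wT(v)r_w.
\end{gather*}
In particular $T(v)=T(w)^{-1}r_vT(w)r_v$. By the claim, this commutes with $T(M_j\cap v^\perp)$. It also commutes with $P'$, since $hw-w\in M_j\cap v^\perp$ for $h\in P'$. Hence $T$ extends to a homomorphism on $M_{j+1}$ which is equivariant for $P'$, $r_w$ and $r_v$.
\end{proof}

\begin{pr}\label{real}
Let $|D|\geq19$ and $|D|\equiv1\pmod6$. Then $G_D^+$ is perfect, and the kernel of the action of $G_D$ on $H$ is central in $G_D^+$. If $D_0\subset D$ is a disk with seven points and $a,a^*\in L_{D_0}$ is a hyperbolic pair, then the image of $G_D^+$ in $O(L_D)$ is generated by the $E(a,v)$ and $E(a^*,v)$ with $v\perp a,a^*$.
\end{pr}

\begin{proof}
Choose the chain so that it starts with a chain of $D_0$; then $\Lambda=L_{D_0}$. Every primitive isotropic $a\in\Lambda$ is $ge$ for some $g\in W$. We put $T_a(v)=gT(g^{-1}v)g^{-1}$, which does not depend on $g$, and $N_a=T_a(a^\perp)$. Reading the basis backwards gives $\Lambda',W',e',P'$ at the other end of the chain, and groups $N_b$ for primitive isotropic $b\in\Lambda'$. We first show:
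\begin{equation}\label{lr}
\text{if } a\in\Lambda,\ b\in\Lambda',\ v\perp a,b,\ \text{ then } T_b(v)\text{ normalizes }N_a,
\end{equation}
and the same with $a$ and $b$ exchanged. Since $W'\subset P$ and $W\subset P'$, we can conjugate to the case $a=e$, $b=e'$. Then $v$ is a combination of the $\alpha_j$ with $j\neq11,\mu-10$. These roots form a connected diagram, and their reflections lie in $P\cap P'$. So each $T_{e'}(\alpha_j)$ is conjugate under $P$ to $T_{e'}(\alpha_\mu)^{\pm1}\in W'$. It therefore lies in $P$, which proves \eqref{lr}.

Choose two orthogonal hyperbolic pairs in $\Lambda$, including the given one, and two in $\Lambda'$. Let $F$ be generated by the eight groups $N_a$. We check the hypotheses of Lemma \ref{crit}.

If $a$ and $b$ are at opposite ends, take $v,w\in L_0$ with $(v,w)=1$. By \eqref{lr}, $[T_a(v),T_b(w)]$ lies in $N_a\cap N_b$. It lifts $E(a,b)^{\pm1}$, so $N_{ab}=N_{ba}$.

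If $a$ and $b\neq a,a^*$ are at the same end, take $c$ at the other end. Now $[T_a(c),T_b(c^*)]$ lies in $N_a\cap N_b$ and lifts $E(a,b)^{\pm1}$, so again $N_{ab}=N_{ba}$. For $v\in L_0$ we have
\begin{equation}\label{comm}
[T_c(v),T_b(c^*)]=T_b(v)\,T_b(c)^{-(v,v)/2},
\end{equation}
so $T_b(v)$ normalizes $N_a$. The remaining conditions are cases of \eqref{lr}. Thus the kernel of $F\to O(L_D)$ is central.

The Steinberg relations include \eqref{comm} for all $b,c$ in different pairs and all $v$ orthogonal to both pairs. It follows that $F$ is perfect, and that it is generated by $N_c$ and $N_{c^*}$ for any one $c$.

It remains to see that $F=G_D^+$. If $j\geq15$, then $s_j$ lies in $P$ and commutes with $W$, so it normalizes $N_c$ for $c\in\Lambda$. If $j\leq14$, it normalizes $N_c$ for $c\in\Lambda'$. So $F$ is normal in $G_D$. By Eichler's criterion, $s_1,\dots,s_{12}$ have the same image in $G_D/F$. For $j\geq13$, the element $s_j$ commutes with $s_{j-3}$ and satisfies the braid relation with $s_{j-2}$. By induction, all the $s_j$ have the same image. Hence $F$ has index two.
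\end{proof}

\subsection{The kernel is central}\label{annulus}$\;$

We now pass from disks to $\C^*$. Winding around the origin produces the powers of $q$, and the relation $\tau_p^2=1$ will force $q^2+q+1=0$.

\begin{pr}\label{central}
The module $L$ is a $\Z[\omega]$-lattice in $H$ with $\lfloor n/10\rfloor$ orthogonal hyperbolic pairs, and $\Gamma_0$ contains the corresponding groups $U_a$. The group $G^+$ is perfect, and $K$ is central in it.
\end{pr}

\begin{proof}
\emph{Step 1. Relations inside disks.}
Let $D$ be a disk with $n-1$ points, and let $K_D=K\cap G_D$. After applying an element of $\Br$, we may assume that $D$ is a neighborhood of $n-2$ standard arcs. Adding either remaining standard arc gives disks $D',D''$ with $n$ points. By Lemma \ref{gen}, $G_{D'}^+$ and $G_{D''}^+$ generate $G^+$. By Proposition \ref{real}, $G^+$ is perfect and centralizes $K_D$.

The group $K_0$ generated by all the $K_D$ is thus central in $G^+$. It is normalized by $\Br$, hence normal in $G$. Put $\bG=G/K_0$. A perfect group modulo its center has trivial center, so it suffices to prove that $K/K_0$ is central in $\bG^+$.

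A \emph{run} is a set of consecutive marked points on the circle, or on its lift, with a thin disk around the arcs joining them. An element of $\bG$ is \emph{short} if it comes from $G_D$ for a run $D$ of at most $1000$ points. Fifty such runs miss some marked point. Therefore:
\begin{equation}\label{faith}
\text{any fifty short elements generate a group acting faithfully on }H.
\end{equation}
Such a group also acts on $\tL$, compatibly with $\pi$: the element $r_v$ acts by the product of the reflections in the $q^mv$. This action is well defined, because the runs lie in a disk with $n$ points, whose lattice is unimodular.

\smallskip
\emph{Step 2. Hyperbolic pairs and their permutations.}
Choose $r=\lfloor n/10\rfloor$ runs of seven points, called \emph{blocks}, separated by gaps of $3$ to $12$ \emph{free} points. Number the lifts of the blocks consecutively by $i\in\Z$. Choose a hyperbolic pair $e_i,f_i$ in the lattice of each, with $e_{i+r}=qe_i$ and $f_{i+r}=qf_i$. Let $\tL_0$ be the orthogonal complement of all these pairs.

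A \emph{hyperbolic letter} is a vector $\pm e_i$ or $\pm f_i$, and its \emph{class} is $i\bmod r$. A \emph{plain letter} is the projection to $\tL_0$ of a root of a lifted standard arc. The letters generate $\tL$, and each is supported on a run of at most eight points.

The map $e_i\mapsto e_{i+1}\mapsto-e_i$, $f_i\mapsto f_{i+1}\mapsto-f_i$, extended by the identity, is a product of three Eichler transformations. By Proposition \ref{real}, it defines a short element $h_i$, depending only on $i\bmod r$. Let $\Sigma\subset\bG\times\operatorname{Aut}(\tL)$ be generated by the $h_i$. By \eqref{faith}, the $h_i^2$ are commuting involutions which generate a normal subgroup. The quotient satisfies the Coxeter relations of the affine symmetric group, and it permutes the indices $i\in\Z$ as that group does. So it is that group.

It follows that the subgroup of $\Sigma$ fixing the letters of at most three given classes is generated by short elements. They are signed transpositions of consecutive remaining indices, and changes of sign at two consecutive remaining indices. This subgroup is transitive on the remaining indices.

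\smallskip
\emph{Step 3. The elements $T_a(v)$.}
Call a pair of letters $(a,v)$ \emph{admissible} if $a$ is hyperbolic, and $v$ is plain or hyperbolic of another class. Call it \emph{close} if both are supported on one lifted run of at most $500$ points. For a close pair, Proposition \ref{real} gives a short element $T_a(v)$ corresponding to $E(a,v)$. It is unique by \eqref{faith}.

If $h\in\Sigma$ takes a close pair to a close pair, then
\begin{equation}\label{equiv}
hT_a(v)h^{-1}=T_{ha}(hv).
\end{equation}
Indeed, this holds for short $h$ by \eqref{faith}. The stabilizer of a pair is generated by short elements. Two close pairs in the same orbit are joined by a sequence of $h_i^{\pm1}$ passing only through close pairs: bring the letters next to each other, exchange them and change their signs if needed, and move them along together.

Every admissible pair is equivalent under $\Sigma$ to a close pair. So \eqref{equiv} defines $T_a(v)$ for all admissible pairs. We have $T_{qa}(qv)=T_a(v)$, and $T_a(b)=T_b(a)^{-1}$ if $b$ is hyperbolic.

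Let $(a,v)$ and $(b,w)$ be admissible, and suppose that neither $b$ nor $w$ has the class of $a$. Then
\begin{multline}\label{conj}
T_b(w)\,T_a(v)\,T_b(w)^{-1}\\
=T_a(v)\prod_{m\in\Z}T_a(q^mw)^{(v,q^mb)}\;T_a(q^mb)^{-(v,q^mw)-\frac12(w,w)(v,q^mb)},
\end{multline}
where at most one $m$ contributes. To prove this, use $\Sigma$ to put $b,w$ on a run of at most $100$ points. Then use the stabilizer of $b,w,v$ to do the same for $a,v$. If the two runs are disjoint in $\C^*$, the two elements commute, as \eqref{conj} asserts. Otherwise, replace $(a,v)$ by $(q^ma,q^mv)$ so that the lifted runs meet. Now \eqref{conj} is an identity between Eichler transformations of one run, and \eqref{faith} applies.

In the same way, if $b$ is hyperbolic, then
\begin{equation}\label{ab}
[T_a(v),T_a(b)]=1\quad\text{if $v$ is plain, or not of the class of $b$, or $v=b^*$.}
\end{equation}

\smallskip
\emph{Step 4. The groups $N_a$.}
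Fix a hyperbolic letter $a$. Let $N_a$ be generated by all the $T_a(v)$, and let $C$ be its commutator subgroup.

Let $v,w$ be both plain, or hyperbolic of the same class. Choose $m$ so that $(v,q^{m'}w)=0$ for $m'\neq m$, and put $\kappa=(v,q^mw)$. Let $b$ be hyperbolic of a new class. Conjugate the relation $[T_a(v),T_a(b^*)]=1$ by $T_b(w)$. By \eqref{conj} and \eqref{ab} we get
\begin{equation}\label{heis}
[T_a(v),T_a(w)]=\bigl[\,T_a(q^mb)^{-\kappa},\ T_a(b^*)T_a(b)^{-(w,w)/2}\,\bigr]^{-1}.
\end{equation}
The class of $b$ can be chosen freely, so \eqref{ab} shows that this commutator is central in $N_a$. Hence $C$ is central. The case $\kappa=0$ shows that $T_a(q^mb)$ and $T_a(b)$ commute for every $b$. So \eqref{heis} reads
\[
[T_a(v),T_a(w)]=c_m^{\,\kappa},\qquad c_m=[T_a(q^mb),T_a(b^*)].
\]
Taking $v,w$ plain with $\kappa=1$, we see that $c_m$ does not depend on $b$. Thus $C$ is generated by the $c_m$, and $c_0=1$.

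Let $M\subset\tL$ be the orthogonal complement of the letters in the class of $a$. The $T_a(v)$ define a surjective homomorphism
\[
\overline T:M\longrightarrow N_a/C.
\]
Indeed, the $e_i,f_i$ are independent, and all relations among plain letters are generated by relations supported on one arc or one block. These hold by \eqref{equiv} and \eqref{faith}.

By \eqref{conj}, $\overline T$ is equivariant for the elements $T_b(w)$ occurring there. It is also equivariant for any short reflection $r_v$ with $v\in\tL_0$. To see this, note that $r_v$ commutes with $\Sigma$ by \eqref{faith}, so that it is enough to consider close pairs.

\smallskip
\emph{Step 5. The relation $\tau^2=1$.}
We show that $\overline T$ vanishes on $M\cap\ker\pi$.

Join consecutive free points by arcs, passing the blocks on the side of the origin. The half twists along these arcs are products of short reflections with roots in $\tL_0$. They generate the group of braids of the free points with total winding number zero, in an annulus that avoids the blocks.

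Let $p,p',p''$ be consecutive free points of one gap, and put $\tau=\tau_p$. The braid $\tau^2\tau_{p''}^{-2}$ belongs to the group just described, and it is trivial in $G$ by Lemma \ref{gen}. Let $v$ be a root of a lift of the standard arc $\gamma$ from $p$ to $p'$. Since $\tau_{p''}$ fixes $v$, equivariance shows that $\ker\overline T$ contains $(\tau^2-1)v$. It contains all multiples of this vector by $\Z[\eta][q^{\pm1}]$, as $v$ was any root of any lift.

Let $\ell$ be the lift of the path of $\tau$ that starts on the chosen lift of $\gamma$. It joins two consecutive lifts of $p$. Replacing $\tau$ by its inverse if needed, we have $\tau(\ell)=q(\ell)$. Let $w\in\tL_0$ be a root of $R(\ell)$. By Fact \ref{sing}(3), there are units $\nu_i$ of $\Z[\eta]$ with
\[
\tau v=v+\nu_1w,\qquad\tau w=\nu_2qw,\qquad\sigma_\gamma w=w+(\nu_3+\nu_4q)v.
\]
The first formula holds because $\tau$ prolongs the lift of $\gamma$ along $\ell$. The last holds because each end of $\ell$ meets one lift of $\gamma$. Therefore $\ker\overline T$ and $\ker\pi$ both contain all multiples of
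\[
(1+\nu_2q)\,w\qquad\text{and}\qquad(1+\nu_2q)(\nu_3+\nu_4q)\,v.
\]
The nondegenerate lattice $R(\gamma)\otimes\Z[\omega]$ embeds in $H$. So the quadratic polynomial in the last expression is divisible by $\lambda=q^2+q+1$. It is then a unit multiple of $\lambda$, and $\lambda v\in\ker\overline T$.

Let $v'$ be a root of the next standard arc with $(v,v')=1$. Conjugating by $T_b(v')$ gives $\lambda b\in\ker\overline T$ for every hyperbolic letter $b\in M$. Conjugating this by $T_{b^*}(v'')$ gives $\lambda v''\in\ker\overline T$ for every plain letter $v''$. So $\lambda M\subset\ker\overline T$.

The $q$-translates of $\ell$ and of $n-1$ consecutive lifted standard arcs form a spanning tree. Hence the quotient of $\tL$ by $\lambda\tL$ and the multiples of $(1+\nu_2q)w$ is generated by $2n-1$ elements over $\Z[\eta]$, and so by $2(2n-1)$ elements over $\Z$. It surjects onto $L$, whose rank over $\Z$ is at least $2\dim H=2(2n-1)$. So this quotient is $L$. It follows that $L$ is a lattice in $H$, and that $\overline T$ factors through $\pi(M)$.

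\smallskip
\emph{Step 6. Conclusion.}
The images of $e_i,f_i$, for $1\leq i\leq r$, are orthogonal hyperbolic pairs in $L$, and $\pi(M)$ is the orthogonal complement of $a,a^*$. Since $\overline T(\lambda q^mb)=1$, we have $c_mc_{m+1}c_{m+2}=1$. So $C$ is generated by $c_1$. This element acts on $L$ by $v\mapsto v\pm(\omega-\bar\omega)\langle v,a\rangle a$, which generates the infinite cyclic center of $U_a$. The quotient of $U_a$ by its center is $\pi(M)$. Hence $N_a\to U_a$ is an isomorphism.

We have $N_{ab}=N_{ba}$, because $T_a(q^mb)=T_b(q^{-m}a)^{-1}$. The remaining hypothesis of Lemma \ref{crit} is \eqref{conj}. So the group $F$ generated by the $N_a$ acts on $L$ with central kernel.

Finally, let $D$ be a run of $31$ points beginning with a block. By Proposition \ref{real} and \eqref{faith}, the image of $G_D^+$ in $\bG$ lies in $F$. These runs cover the standard arcs, and consecutive ones share an arc. By Lemma \ref{gen}, $F=\bG^+$.
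\end{proof}

\subsection{Proof of Theorem \ref{kernel}}\label{finite}$\;$

By Proposition \ref{central} and Fact \ref{lat}, $\Gamma_0$ has finite index in $SU(L)$. It is finitely presented and $G^+$ is finitely generated, so the central subgroup $K$ is finitely generated. As $G^+$ is perfect, there is an exact sequence
\[
0\longrightarrow\operatorname{Hom}(K,\Q)\longrightarrow H^2(\Gamma_0,\Q)\longrightarrow H^2(G^+,\Q).
\]
The middle term has dimension one. So $K$ is finite as soon as the last map is not zero. Let $c\in H^2(\Gamma_0,\Q)$ be the first Chern class of a maximal negative definite subbundle of the flat bundle with fiber $H$. We find a curve on which $c$ does not vanish.

Take a general map $\C\to V$ whose coordinates are polynomials with degrees equal to their weights. It meets the discriminant transversally at general points, and a large circle maps to $z_\infty$. Choose a torsion-free subgroup of finite index in $\Gamma_0$. Let $Q\to\mathbb P^1$ be the smooth completion of a component of the corresponding cover, and let $N$ be its degree. The cover has ramification index two over $\Delta$ and is unramified at infinity. So its monodromy lifts to a homomorphism $\pi_1(Q)\to G^+$, and the variation extends to $Q$.

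The degree of $c$ on $Q$ is that of $H^{2,0}\oplus H^{0,2}$. Up to sign, this is the difference of the degrees of the two bundles of holomorphic $2$-forms with characters $\omega$ and $\bar\omega$. The $\theta_j$ with $j\equiv2$, respectively $j\equiv1\pmod3$, are frames of these bundles at all finite points; at the nodal fibers this follows by simultaneous resolution. The form $\theta_j$ has weight $2j+2-n$, so it vanishes to order $n-2j-2$ at each of the $N$ points at infinity. Hence
\[
\deg c|_Q=\pm N\sum_{i=0}^{k-1}\Bigl(\bigl(n-2(3i+1)-2\bigr)-\bigl(n-2(3i+2)-2\bigr)\Bigr)=\pm2kN\neq0.
\]
This proves Theorem \ref{kernel}.\qed

\section{The two surfaces}\label{surfaces}

Fix a torsion-free subgroup $\Gamma\subset\Gamma_0$ of finite index, and let $G'\subset G^+$ be its preimage.

\subsection{Construction of $X$ and $X'$}$\;$

\begin{pr}\label{X}
There is a smooth projective surface $X$ with surjections $G'\to\pi_1(X)\to\Gamma$, whose composite is the monodromy, such that $H$ defines a variation on $X$ with Hodge numbers $(k,10k+1,k)$.
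\end{pr}

\begin{proof}
Let $Z$ be the normalization of $Y$ in the finite cover of $V\setminus\Delta$ defined by $\Gamma$. The fundamental group of this cover surjects onto that of the smooth locus $Z^{\rm sm}$. Each defining relator of $G$ is a loop around a general point of a divisor of $Y$, and has trivial monodromy. All its lifts are therefore closed loops around divisors of $Z$, and they die in $Z^{\rm sm}$. Thus $\pi_1(Z^{\rm sm})$ is a quotient of $G'$.

By Lemma \ref{bdry}, the local monodromy groups on $Z$ are finite outside a closed subset of codimension at least three. They are trivial there, because $\Gamma$ is torsion-free.

Let $X_0\subset Z$ be a general linear section of dimension two. It misses that subset. Let $X\to X_0$ be a resolution which is an isomorphism over $X_0\cap Z^{\rm sm}$. By Fact \ref{lef}, $\pi_1(Z^{\rm sm})=\pi_1(X_0\cap Z^{\rm sm})$, and this group surjects onto $\pi_1(X)$. The local system extends to $X$, with monodromy group $\Gamma$. By Fact \ref{vhs}, so does the variation of \S\ref{family}.
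\end{proof}

\begin{pr}\label{Xprime}
Let $\Pi$ be any central extension of $\Gamma$ by a finite group $K'$. There is a smooth projective surface $X'$ with $\pi_1(X')\cong\Pi$, and a generically finite holomorphic map $X'\to\Gamma\backslash\mathcal D$ inducing $\Pi\to\Gamma$.
\end{pr}

\begin{proof}
The boundary of the Baily--Borel compactification of $\Gamma\backslash\mathcal D$ has codimension $12k$. So a general linear section of dimension two is a smooth projective surface $X_1\subset\Gamma\backslash\mathcal D$. By Fact \ref{lef}, $\pi_1(X_1)=\Gamma$.

For each character $\chi$ of $K'$, the extension defines a torsion class in $H^2(X_1,\mathcal O^*)$. On a smooth projective surface every such class comes from an Azumaya algebra \cite{Gro}. Equivalently, there is a nonzero $\Pi$-equivariant holomorphic vector bundle $\mathcal E_\chi$ on the universal cover of $X_1$, on which $K'$ acts by $\chi$.

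The projective bundle of $\bigoplus_\chi\mathcal E_\chi^{\oplus3}$ is simply connected. The group $\Pi$ acts on it properly, and freely outside a subset of codimension at least three. The quotient is a normal variety, projective over $X_1$. Let $X'$ be a general linear section of dimension two of this quotient. It lies in the image of the free locus, so it is smooth, and $\pi_1(X')=\Pi$ by Fact \ref{lef}. It is generically finite over $X_1$.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{siu}}$\;$

\begin{proof}[Proof of Theorem \ref{main}]
Take $X$ from Proposition \ref{X}, and put $\Pi=\pi_1(X)$. The kernel of $\Pi\to\Gamma$ is a quotient of $K$, so it is finite and central by Theorem \ref{kernel}. Take $X'$ from Proposition \ref{Xprime}.

The representation $H$ is irreducible, since $\Gamma$ is Zariski dense. By Fact \ref{lat}, $H^1(\Pi,\operatorname{End}H)=H^1(\Gamma,\operatorname{End}H)=0$. On $X$ it underlies a variation with Hodge numbers $(k,10k+1,k)$. On $X'$ it underlies the pull-back of the tautological variation on $\Gamma\backslash\mathcal D$, with Hodge numbers $(2k,10k+1)$. By Fact \ref{vhs}, these are the Hodge numbers of $\V$ on the two surfaces.
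\end{proof}

\begin{proof}[Proof of Corollary \ref{siu}]
The assertion on $X'$ is part of Proposition \ref{Xprime}.

Let $\varphi$ be a holomorphic map from the universal cover of $X$ to a bounded symmetric domain, equivariant for a homomorphism $\rho$ to its automorphism group. We may replace $X$ by a finite \'etale cover, and assume that the Zariski closure $\mathbf M$ of the image of $\rho$ is connected. The complexified Lie algebra $\mathfrak g$ of the automorphism group defines a variation on $X$ with three Hodge pieces. By Fact \ref{vhs}, $\mathbf M$ is reductive. It is semisimple because $b_1(X)=0$.

Suppose that the adjoint group of $\mathbf M$ has a noncompact simple factor. The finite central kernel of $\Pi\to\Gamma$ maps trivially to it. By Fact \ref{lat}(2), the complexified Lie algebra of that factor is $\mathfrak{sl}(\V)$ as a local system. Thus $\mathfrak{sl}(\V)$ is an irreducible summand of $\mathfrak g$, and it has at most three Hodge pieces by Fact \ref{vhs}. But by Theorem \ref{main} it has five.

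So $\mathbf M$ is compact and fixes a point of the domain. The squared distance to this point is strictly plurisubharmonic, and its pull-back by $\varphi$ descends to the compact surface $X$. It is therefore constant, and so is $\varphi$. The last assertion follows by applying this to $\mathcal D$ and to its complex conjugate.
\end{proof}

\end{document}
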